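\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bS}{\mathbf S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\fh}{\mathfrak h}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Landau--Lifshitz equation and the exchange stiffness for the dynamics of a quantum ferromagnet at fixed spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

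\begin{document}
\maketitle

\begin{abstract}
We study short-range, $SU(2)$-invariant quantum lattice systems with fully polarized ground states. They include the Heisenberg ferromagnet, for every spin and in every dimension, and a half-filled Hubbard model with direct exchange. For spin textures varying on a length $N\gg1$, we prove that the many-body dynamics at times of order $N^2$ follows the Landau--Lifshitz equation, as long as the latter has a smooth solution. The spin and the interaction are kept fixed, and no ergodicity is assumed. The exchange stiffness in the limit equation is the classical one, lowered by a second-order term due to the gapped excitations.\\
\textbf{Keywords:} quantum ferromagnets, Landau--Lifshitz equation, hydrodynamic limit, adiabatic elimination.\\
\textbf{Mathematics Subject Classification:} 82C10, 82D40, 35Q60.
\end{abstract}

\section{Introduction}

In a cold ferromagnet neighbouring spins are almost parallel, while their common direction may vary slowly through the sample. Since the work of Landau and Lifshitz \cite{LL}, the motion of this direction has been described by a nonlinear partial differential equation for a unit vector field. The underlying spins, however, are quantum objects. They are often of size $1/2$ and interact with only a few neighbours. The rigorous derivations we know of give up one of these features: they let the spin tend to infinity or use an interaction of mean-field type \cite{MPS,FKL}. For a fixed short-range model, even the spin-$1/2$ Heisenberg model, the derivation has to our knowledge remained open.

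Here the microscopic model is fixed. The only large parameter is the length $N$ on which the magnetization varies. This produces two time scales. The texture moves over times of order $N^2$, whereas optical magnons and charge excitations oscillate over times of order one. The texture couples to these fast excitations with strength $N^{-1}$, so the second-order effect of the coupling is visible on the slow scale.

We prove that the Landau--Lifshitz equation holds for times of order $N^2$, and we identify this second-order effect. The main idea comes from the work of Leopold, Mitrouskas, Rademacher, Schlein and Seiringer \cite{LMRSS} on the strongly coupled polaron, where the coupling constant plays the role of $N$. They use the gap of the fast system to write the coupling as a time derivative, integrate by parts, and retain the resulting second-order term in the effective dynamics. A ferromagnet is an extended system and has no gap, and two further observations are needed. First, the total spin current maps the polarized state into a sector in which a gap survives. Second, after the integration by parts the remaining current is a discrete gradient, up to terms controlled by a relative energy.

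\subsection{Model and results}

Each site of $\Z^d$, $d\ge1$, carries a finite-dimensional Hilbert space $\fh$ with a unitary representation of $SU(2)$, generated by $\bS=(S^1,S^2,S^3)$. We allow $\fh$ to be a fermionic Fock space. In that case the rotations are required to preserve parity, and all operators are understood to be even. We write $\cA_Q$ for the operators supported in a finite set $Q$, $\cA$ for the norm closure of their union, $\tau_x$ for the translations, and $Q_r=[-r,r]^d\cap\Z^d$. One-site operators are placed at the origin, and $\bS_x=\tau_x\bS$.

Fix an irreducible subspace $\fh_0\subset\fh$ of spin $S>0$, of definite parity in the fermionic case. For $m\in\Sp$, let $|m\rangle\in\fh_0$ be a unit vector with $m\cdot\bS|m\rangle=S|m\rangle$. Let $P_m=|m\rangle\langle m|$, and let $\omega_m$ be the corresponding product state on $\cA$. We put $\omega=\omega_{\mathsf e}$ with $\mathsf e=(0,0,1)$. Finally, $\Pi_Q\in\cA_Q$ denotes the projection onto the span of the vectors $|m\rangle^{\otimes Q}$, which is a multiplet of total spin $S|Q|$.

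\begin{assumption}\label{ass}
The Hamiltonian is the formal sum $H=\sum_x h_x$, $h_x=\tau_xh$. Here $h\in\cA_{Q_R}$ for some $R\ge1$, $h$ is $SU(2)$-invariant, $h\ge0$, and $\ker h=\operatorname{ran}\Pi_{Q_R}$.
\end{assumption}

The basic example is the Heisenberg ferromagnet
\begin{equation}\label{heis}
H=\sum_{\{x,y\}:\,|x-y|=1}\big(S^2-\bS_x\cdot\bS_y\big),\qquad \fh=\fh_0=\mathbb C^{2S+1},
\end{equation}
where $h$ is a multiple of the sum over the bonds in $Q_1$. An electronic example is given in Remark \ref{rem:hub}.

To include external fields and magnetic anisotropy, fix a smooth function $w$ from $\T^d=\mathbb R^d/\Z^d$ to the self-adjoint elements of $\cA_{Q_R}$. We measure time in units of $N^2$, so that states evolve by
\begin{equation}\label{dyn}
\frac{d}{dt}\rho_t(B)=\rho_t\Big(i\Big[N^2H+\sum_x\tau_xw(x/N),\,B\Big]\Big).
\end{equation}
We consider \emph{periodic} states, meaning states invariant under $\tau_x$ for $x\in N\Z^d$. This property is preserved by \eqref{dyn}. We write $\Lambda_N=\{0,\dots,N-1\}^d$.

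The coefficient of the limit equation is defined as follows. For a triple $v$ of operators we set $v^\pm=v^1\pm iv^2$.

\begin{definition}\label{def:D}
For $1\le k\le d$, let $M_k=\sum_{y\in Q_R}y_k\bS_y$, and let $j_k=i[h,M_k]$ be the spin current. On the discrete torus of side $L$, let $H_L$ be the Hamiltonian, $\mathcal R_L$ its inverse on $(\ker H_L)^\perp$, $\Omega_L$ the product of the vectors $|\mathsf e\rangle$, and $I_k=\sum_x\tau_xj_k^-$. The \emph{exchange stiffness} is the matrix
\begin{equation}\label{D}
D_{kl}=\frac1{2S}\Big(\omega\big(M_k^+hM_l^-\big)-\lim_{L\to\infty}L^{-d}\big\langle I_k\Omega_L,\mathcal R_LI_l\Omega_L\big\rangle\Big).
\end{equation}
\end{definition}

Lemma \ref{lem:X} shows that the limit exists, that $D$ is Hermitian and positive definite, and that the second term vanishes if $\fh=\fh_0$. The first term is the stiffness predicted by product states. The second is the counterpart of the quadratic operator in the Bogoliubov dynamics of \cite{LMRSS}.

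Let $\mathsf w(u,m)=\omega_m(w(u))$, extended smoothly to $m\in\mathbb R^3$. With repeated indices $k,l$ summed, the energy of a smooth map $m:\T^d\to\Sp$ is
\begin{equation}\label{E}
\cE(m)=\int_{\T^d}\big(\epsilon_m+\mathsf w(u,m)\big)\,du,\qquad
\epsilon_m=\frac S2D_{kl}\Big(\partial_km\cdot\partial_lm+i\,m\cdot(\partial_km\times\partial_lm)\Big).
\end{equation}
The second part of $\epsilon_m$ is a topological density. It is absent if $D$ is real. The Landau--Lifshitz equation reads
\begin{equation}\label{LL}
S\,\partial_tn=\kappa(n)\times n,\qquad \kappa(m)=-SD_{kl}\partial_k\partial_lm+\nabla_m\mathsf w(u,m).
\end{equation}
For $w=0$ this is the Schr\"odinger map equation, which has a smooth solution for short times for all smooth initial data \cite{DW}. We put $\beta=2d/(3d+2)$.

\begin{theorem}\label{thm:main}
Let Assumption \ref{ass} hold, and let $n:[0,T]\times\T^d\to\Sp$ be a smooth solution of \eqref{LL} with initial value $n_0$. There is a constant $C$ such that the following holds for all $N\geq1$ and $\eta\in[0,1]$. If $\rho_0$ is a periodic state with
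\begin{equation}\label{init}
\begin{aligned}
N^{-d}\sum_{x\in\Lambda_N}\big|S^{-1}\rho_0(\bS_x)-n_0(x/N)\big|&\le\eta,\\
N^{-d}\sum_{x\in\Lambda_N}\rho_0\big(N^2h_x+\tau_xw(x/N)\big)&\le\cE(n_0)+\eta,
\end{aligned}
\end{equation}
then, for all $t\in[0,T]$,
\begin{equation}\label{main}
N^{-d}\sum_{x\in\Lambda_N}\rho_t\big(1-\tau_xP_{n(t,x/N)}\big)\le C\big(\eta+N^{-\beta}\big).
\end{equation}
Periodic states satisfying \eqref{init} with $\eta=O(N^{-1})$ exist. If $\fh=\fh_0$, one can take the product of the coherent states $|n_0(x/N)\rangle$.
\end{theorem}

\begin{remark}
For the Heisenberg model \eqref{heis} we have $D_{kl}=S\delta_{kl}$. Thus for $w=0$, any $S\geq1/2$ and any $d$, a product of coherent states evolves according to $\partial_tn=S\,n\times\Delta n$. The map $n_0$ need not be close to a constant, and it may have non-zero degree.
\end{remark}

The estimates behind Theorem \ref{thm:main} also determine all local observables and the local energy density. In particular, no macroscopic part of the energy is converted into heat.

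\begin{theorem}\label{thm:local}
Under the assumptions of Theorem \ref{thm:main}, including \eqref{init}, we have for every local operator $B$ and all $t\in[0,T]$
\begin{align}
N^{-d}\sum_{x\in\Lambda_N}\big|\rho_t(\tau_xB)-\omega_{n(t,x/N)}(B)\big|^2&\le C_B\big(\eta+N^{-\beta}\big),\label{loc1}\\
N^{-d}\sum_{x\in\Lambda_N}\big|N^2\rho_t(h_x)-\epsilon_{n(t)}(x/N)\big|&\le C\big(\eta+N^{-\beta}\big)^{1/2}.\label{loc2}
\end{align}
\end{theorem}

The second term in \eqref{D} cannot be omitted, as the following example shows. Its proof is given in Section \ref{sec:hub}.

\begin{remark}\label{rem:hub}
Consider spin-$1/2$ fermions with the Hamiltonian
\begin{equation}\label{hub}
H=\sum_{\{x,y\}:\,|x-y|=1}\Big(-\mathsf t\sum_\sigma(c_{x\sigma}^*c_{y\sigma}+c_{y\sigma}^*c_{x\sigma})+\mathsf J\big(\tfrac14-\bS_x\cdot\bS_y\big)\Big)+\frac{\mathsf U}2\sum_x(\hat n_x-1)^2,
\end{equation}
where $\hat n_x=\sum_\sigma c_{x\sigma}^*c_{x\sigma}$, and let $\fh_0$ be the singly occupied subspace. If $\mathsf J,\mathsf U>0$ and $\mathsf J(\mathsf J+2\mathsf U/d)>16\mathsf t^2$, then Assumption \ref{ass} holds, and
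\begin{equation}\label{Dhub}
D_{kl}=\Big(\frac{\mathsf J}2-\frac{2\mathsf t^2}{\mathsf U+(d-\frac14)\mathsf J}\Big)\delta_{kl}.
\end{equation}
For $w=0$ and $\mathsf t\neq0$, the classical stiffness $\mathsf J/2$ therefore predicts the wrong speed for every non-stationary texture.
\end{remark}

\begin{remark}
We do not expect the exponent $\beta$ to be optimal. If the second term in \eqref{D} is non-zero, product states in general violate the energy condition in \eqref{init}. They then have to be dressed as in Lemma \ref{lem:dress}. We do not treat ferromagnets with entangled polarized states, such as those of \cite{T}, nor times beyond a singularity of \eqref{LL}.
\end{remark}

Section \ref{sec:prel} collects facts about \eqref{LL} and about states of low energy, and constructs a corrected spin current. Sections \ref{sec:main}, \ref{sec:local} and \ref{sec:hub} contain the proofs of Theorem \ref{thm:main}, Theorem \ref{thm:local} and Remark \ref{rem:hub}.

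\paragraph{Comparison with the literature.}
The closest earlier results are those of Moser, Prets and Spitzer \cite{MPS}, who derived Landau--Lifshitz equations in a mean-field limit, and of Fr\"ohlich, Knowles and Lenzmann \cite{FKL}, who treated the large-spin limit and a mean-field continuum limit. The passage from a classical spin lattice to the continuum was studied in \cite{SSB}. At fixed spin, the spin-wave approximation for the free energy was proved in \cite{CGS}. For the dynamics of spin-$1/2$ chains, Landau--Lifshitz behaviour has been supported by non-rigorous and numerical work \cite{GMI,MPP}. The derivation of the Euler equations from quantum dynamics in \cite{NY} also keeps the interaction fixed, but it relies on ergodicity assumptions. Ferromagnetic ground states for models like \eqref{hub} were established in \cite{SV}.

Our method combines several known ideas. The integration by parts against a gap was used for the polaron in \cite{G,M,LMRSS}. We implement it with the quasi-local inverse of the Liouvillian from \cite{HW,BMNS}, as is done for gapped many-body systems in \cite{BDF}. The Gr\"onwall argument is a relative entropy or modulated energy argument \cite{Y,Br}. The splitting of a current into a gradient and a time derivative is a Hamiltonian analogue of the non-gradient method for stochastic systems \cite{V,Q}. The second step in the proof of Lemma \ref{lem:dec} adapts a technique from the stability theory of frustration-free Hamiltonians \cite{MZ}.

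\section{Preliminaries}\label{sec:prel}

\subsection{Notation}

Constants $C,c>0$ are independent of $N$, of time and of the state. We write $O(r^{-\infty})$ for a bound by $C_p(1+r)^{-p}$ for every $p$. We set $\Pi_r=\Pi_{Q_r}$, $P_m^Q=\prod_{z\in Q}\tau_zP_m$ and $P_m^r=P_m^{Q_r}$, and we drop the subscript if $m=\mathsf e$. Let $\Omega$ be the cyclic vector in the GNS representation of $\omega$. Since $P^Q$ has rank one on $Q$,
\begin{equation}\label{rankone}
\|VP^Q\|=\|V\Omega\|\qquad\text{for }V\in\cA_Q.
\end{equation}
A \emph{vector operator} is a triple that transforms like $\bS$ under global rotations.

Let $\mathbb E_r$ be the tracial conditional expectation onto $\cA_{Q_r}$. Let $\cQ$ be the set of $B\in\cA$ for which
\[
\|B\|_p=\|B\|+\sup_r(1+r)^p\|B-\mathbb E_rB\|
\]
is finite for every $p$. Each $B\in\cQ$ is the sum of its \emph{local pieces} $(\mathbb E_r-\mathbb E_{r-1})B\in\cA_{Q_r}$, where $\mathbb E_{-1}=0$. Their norms are $O(r^{-\infty})$. Expanding in local pieces, one sees that $\cQ$ is a $*$-algebra on which the global rotations act smoothly. Moreover, for $B,B'\in\cQ$,
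\[
\|[B,\tau_yB']\|_p+|\omega(B\,\tau_yB')-\omega(B)\omega(B')|=O(|y|^{-\infty}).
\]
Hence commutators with formal sums such as $\sum_yy_k\bS_y$, $\sum_y\tau_yB'$ or $\bS_{\rm tot}=\sum_y\bS_y$ map $\cQ$ to itself.

We use two standard consequences of Lieb--Robinson bounds \cite{LR,NSY1,NSY2}.
\begin{itemize}
\item Let $\alpha_s(B)=e^{isH}Be^{-isH}$. For local $B$, we have $\|(1-\mathbb E_r)\alpha_s(B)\|\le C_Be^{C|s|-r}$, and so $\|\alpha_s(B)\|_p\le C_{B,p}(1+|s|)^p$. The same bound holds uniformly on discrete tori, and the torus dynamics converges to $\alpha_s$ on local operators.
\item If the self-adjoint operators $B(x)$ form a bounded subset of $\cQ$, then $\sum_x\tau_xB(x)$ generates a group of automorphisms of $\cA$. Its generator acts on $\cQ$ by the commutator.
\end{itemize}

For a periodic state $\rho$ and a function $B:\T^d\to\cQ$ we write
\[
\av{B}=N^{-d}\sum_{x\in\Lambda_N}\rho\big(\tau_xB(x/N)\big).
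\]
This average obeys the Cauchy--Schwarz inequality, and by periodicity
\begin{equation}\label{shift}
\av{\tau_yB(\cdot+y/N)}=\av B .
\end{equation}
For a smooth map $n:\T^d\to\Sp$ we put $\nu=\av{1-P_n}$. We have $1-P_n^r\le\sum_{z\in Q_r}\tau_z(1-P_n)$ and $\|P_{n(u)}-P_{n(u+z/N)}\|\le C|z|/N$. Therefore \eqref{shift} gives
\begin{equation}\label{Pr}
\av{1-P_n^r}\le C(1+r)^{d+2}\big(\nu+N^{-2}\big).
\end{equation}

\subsection{Properties of the Landau--Lifshitz equation}

We call a functional $\Phi$ on smooth maps $\T^d\to\Sp$ \emph{flat at $n$} if $\Phi(m_\theta)=O(\theta^2)$ as $\the\relax\theta\to0$ for every smooth field $v\perp n$, where $m_\theta=(n+\theta v)/|n+\theta v|$.

\begin{lemma}\label{lem:LL}
Let $n$ be a smooth solution of \eqref{LL}, let $\lambda\in\mathbb R$, and set $b=\kappa(n)+\lambda n$. Then $\cE(n)$ is constant in time and $b\cdot\dot n=0$. At each time, the functionals
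\[
\Phi_1(m)=\cE(m)-\cE(n)-\int\kappa(n)\cdot(m-n),\qquad
\Phi_2(m)=\int\Big(S\,\dot b\cdot(m-n)+b\cdot\big(\kappa(m)\times m\big)\Big)
\]
are flat at $n$.
\end{lemma}

\begin{proof}
The first variation of $\int m\cdot(\partial_km\times\partial_lm)$ at $n$ is $3\int v\cdot(\partial_kn\times\partial_ln)$. It vanishes because the three vectors are tangent. Hence $\int\kappa(n)\cdot v$ is the first variation of $\cE$, and $\Phi_1$ is flat. By \eqref{LL}, $\dot n$ is orthogonal to $n$ and to $\kappa(n)$. This gives the conservation of $\cE$, as well as $b\cdot\dot n=0$ and $\Phi_2(n)=0$.

Let $\mathcal L$ be the linearization of $\kappa$ at $n$. It is symmetric, and $\dot b=(\mathcal L+\lambda)\dot n$. Since $n\times b=n\times\kappa(n)=-S\dot n$, the first variation of $\Phi_2$ is
\[
\int\Big(S\,\dot b\cdot v+b\cdot(\mathcal Lv\times n)+b\cdot(\kappa(n)\times v)\Big)
=S\int\Big(\dot b\cdot v-\dot n\cdot\mathcal Lv-\lambda\,\dot n\cdot v\Big)=0.\qedhere
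\]
\end{proof}

\subsection{Bounds on states of low energy}

We start with a bound on local gaps, which is well known for the Heisenberg model (see, e.g., \cite{CGS}).

\begin{lemma}\label{lem:gap}
For $r\ge R$, the operator $K_r=\sum_{y\in Q_{r-R}}h_y$ satisfies $K_r\Pi_r=0$ and $K_r\ge cr^{-2}(1-\Pi_r)$. Moreover, $h\ge\gamma(1-\Pi_{\{0\}})$ for some $\gamma>0$.
\end{lemma}

\begin{proof}
The identity $K_r\Pi_r=0$ is clear. By Assumption \ref{ass}, $h\ge\gamma(1-\Pi_{Q_R})\ge\gamma(1-\Pi_Q)$ for all $Q\subset Q_R$. Hence $K_r\ge c\sum_e(1-\Pi_e)$, where $e$ runs over the bonds in $Q_r$. The last sum leaves $\fh_0^{\otimes Q_r}$ invariant and is at least $1$ on its orthogonal complement.

On $\fh_0^{\otimes Q_r}$ we represent each spin by $2S$ symmetrized spins $1/2$. Then $S^2-\bS_x\cdot\bS_y=\frac14\sum_\pi(1-\pi)^2$, where $\pi$ runs over the transpositions of a spin at $x$ with a spin at $y$. Join $x$ to $y$ by a path that adjusts one coordinate after the other. Each $\pi$ is a product of $O(r)$ transpositions across the bonds of this path, and each bond occurs at most twice. Telescoping and the Cauchy--Schwarz inequality give
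\[
S^2-\bS_x\cdot\bS_y\le Cr\sum_{e\in\text{path}}(1-\Pi_e).
\]
Every bond lies on $O(r^{d+1})$ paths. With $S_r=S|Q_r|$ we conclude that
\[
2S_r(1-\Pi_r)\le S_r(S_r+1)-\Big(\sum_{x\in Q_r}\bS_x\Big)^2=\sum_{x\ne y}\big(S^2-\bS_x\cdot\bS_y\big)\le Cr^{d+2}\sum_e(1-\Pi_e).\qedhere
\]
\end{proof}

Consequently, a state of energy density $O(N^{-2})$ is locally close to a mixture of the states $\omega_m$. This allows us to linearize observables of order one around a given texture.

\begin{lemma}\label{lem:dF}
Let $n:\T^d\to\Sp$ and $F:\T^d\to\cQ$ be smooth, with $F=F^*$. Let $\zeta(u)\perp n(u)$ be the gradient of $m\mapsto\omega_m(F(u))$ on $\Sp$ at $n(u)$. For every $E_0$ there is a $C$ such that all periodic states with $N^2\av h\le E_0$ satisfy
\[
\Big|\av F-\int\omega_{n}(F)\,du-S^{-1}\av{\zeta\cdot\bS}\Big|\le C\big(\nu+N^{-\beta}\big).
\]
\end{lemma}

\begin{proof}
We use the quantum de Finetti theorem \cite{CKMR,LNR} in the following form. For every state on the symmetric subspace of $q$ spins $1/2$ there is a probability measure $\mu$ on $\Sp$ such that, for all $q'\le q$, the $q'$-body marginal is within $Cq'/q$ in trace norm of $\int|m\rangle\langle m|^{\otimes q'}d\mu(m)$.

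Let $\ell\ge R$ and $\delta_x=\rho(\tau_x(1-\Pi_\ell))$. On $\cA_{Q_\ell}$, the state $\rho\circ\tau_x$ is within $2\sqrt{\delta_x}$ of a state supported in $\operatorname{ran}\Pi_\ell$. This range is the symmetric subspace of $2S|Q_\ell|$ spins $1/2$. For $r\le\ell$, an element of $\cA_{Q_r}$ compresses to an operator on $2S|Q_r|$ of these spins. We apply the de Finetti theorem to the local pieces of $B\in\cQ$ with $r\le\ell$, and bound the other pieces by their norms. This gives probability measures $\mu_x$, independent of $B$, such that
\begin{equation}\label{dF}
\Big|\rho(\tau_xB)-\int\omega_m(B)\,d\mu_x(m)\Big|\le C\|B\|_{d+2}\big(\ell^{-d}+\sqrt{\delta_x}\big).
\end{equation}
By Lemma \ref{lem:gap}, the average of $\delta_x$ over $\Lambda_N$ is at most $C\ell^{d+2}N^{-2}$. For $\ell=R+\lceil N^{2/(3d+2)}\rceil$, the last factor in \eqref{dF} therefore has average $O(N^{-\beta})$.

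Put $\tilde F=F-\omega_n(F)-S^{-1}\zeta\cdot\bS$. Taylor's theorem and the identity $\omega_m(P_n)=(1-|m-n|^2/4)^{2S}$ give
\[
|\omega_m(\tilde F)|\le C|m-n|^2\le4C\,\omega_m(1-P_n).
\]
Applying \eqref{dF} to $\tilde F$ and to $1-P_n$ yields $|\av{\tilde F}|\le C(\nu+N^{-\beta})$. Finally, the Riemann sum $\av{\omega_n(F)}$ differs from the integral by $O(N^{-1})$.
\end{proof}

\subsection{The corrected spin current}

The next lemma carries out the integration by parts against the gap.

\begin{lemma}\label{lem:X}
There are vector operators $X_1,\dots,X_d$ with self-adjoint components in $\cQ$, equal to zero if $\fh=\fh_0$, with the following properties. Define
\begin{equation}\label{GJ}
Z_k=\sum_{y\in\Z^d}\big(y_k\bS_y+\tau_yX_k\big),\qquad G_k=i[h^{1/2},Z_k],\qquad J_k=i[h,Z_k]=h^{1/2}G_k+G_kh^{1/2}.
\end{equation}
Then
\begin{equation}\label{cell}
\sum_x\omega(B^*\tau_xJ_k)=0\qquad\text{for all }B\in\cQ.
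\end{equation}
The limit in \eqref{D} exists, $D$ is positive definite, and for $a,a'\in\mathbb R^3$ and $m\in\Sp$,
\begin{equation}\label{GG}
\omega_m\big((a\cdot G_k)(a'\cdot G_l)\big)=\frac S2D_{kl}\Big((a\times m)\cdot(a'\times m)+i\,m\cdot(a\times a')\Big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{The gap.} On the torus of side $L$, let $\mathcal V$ be the space of vectors that transform like $\Omega_L$ under translations, have $S^3_{\rm tot}=SL^d-1$, and are orthogonal to $S^-_{\rm tot}\Omega_L$. This space is invariant under $H_L$. It contains $I_k\Omega_L$, since $j_k^-\Omega_L=ihM_k^-\Omega_L$ and $hS^-_{\rm tot}\Omega_L=0$.

The projection $\Pi^0=\prod_x\Pi_{\{x\}}$ also leaves $\mathcal V$ invariant. A vector in $\mathcal V\cap\operatorname{ran}\Pi^0$ is a combination of the vectors $S_x^-\Omega_L$ with constant coefficients, so it is zero. Thus $\Pi^0$ vanishes on $\mathcal V$. Lemma \ref{lem:gap} gives $H_L\ge\gamma(1-\Pi^0)$, and hence
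\begin{equation}\label{sector}
H_L\ge\gamma\quad\text{on }\mathcal V,\text{ uniformly in }L.
\end{equation}
If $\fh=\fh_0$, then $\mathcal V=\{0\}$ and $I_k\Omega_L=0$.

\emph{The corrector.} Write $\hat\phi(E)=\int\phi(s)e^{isE}ds$. Choose a real even Schwartz function $\chi$ with $\hat\chi(0)=1$ and $\operatorname{supp}\hat\chi\subset(-\gamma,\gamma)$. Let $\Theta$ be the odd function with $\Theta(s)=\int_s^\infty\chi$ for $s>0$. Then $\Theta'=\delta-\chi$, so $\hat\Theta(E)=i/E$ for $E\ge\gamma$. Put $X_k=\int\Theta(s)\alpha_s(j_k)\,ds$. This is a vector operator with components in $\cQ$, and integration by parts in $s$ gives
\begin{equation}\label{ibp}
j_k+i[H,X_k]=\int\chi(s)\alpha_s(j_k)\,ds.
\end{equation}

Let $B$ be local. Then $\langle B\Omega_L,e^{isH_L}I_k\Omega_L\rangle$ is the sum over $x$ of the torus versions of $\omega(B^*\tau_x\alpha_s(j_k^-))$. We have $\omega(\alpha_s(j_k))=\omega(j_k)=0$, and $\omega$ is a product state. By the Lieb--Robinson bound, these terms are therefore bounded by $C\min\{1,e^{C|s|-c|x|}\}$, uniformly in $L$. For $\phi\in\{\chi,\Theta\}$, dominated convergence gives
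\begin{equation}\label{lim}
\lim_{L\to\infty}\big\langle B\Omega_L,\hat\phi(H_L)I_k\Omega_L\big\rangle=\sum_x\omega\Big(B^*\tau_x\int\phi(s)\alpha_s(j_k^-)\,ds\Big).
\end{equation}
For $\phi=\chi$, the left side vanishes by \eqref{sector}. After summation over $x$, we may exchange $i[H,X_k]=\sum_yi[h_y,X_k]$ for $\sum_yi[h,\tau_yX_k]$. Hence \eqref{ibp} gives \eqref{cell} for the component $J_k^-$ and local $B$. It extends to $B\in\cQ$ by continuity. The components $j_k^3$ and $j_k^+$ annihilate $\Omega$, and so do the corresponding components of $X_k$, $G_k$ and $J_k$. This proves \eqref{cell}.

For $\phi=\Theta$ and $B=j_k^-$, equation \eqref{lim} shows that
\begin{equation}\label{kubo}
i\lim_{L\to\infty}L^{-d}\big\langle I_k\Omega_L,\mathcal R_LI_l\Omega_L\big\rangle=\sum_y\omega\big(j_k^+\tau_yX_l^-\big).
\end{equation}
If $\fh=\fh_0$, we take $X_k=0$ instead. Then \eqref{cell} and \eqref{kubo} hold because $I_k\Omega_L=0$.

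\emph{The stiffness.} We have
\[
G_k^-\Omega=ih^{1/2}M_k^-\Omega+i\sum_yh^{1/2}\tau_yX_k^-\Omega,\qquad h^{1/2}G_l^-\Omega=J_l^-\Omega.
\]
By \eqref{cell}, the sum over $y$ is orthogonal to $G_l^-\Omega$. Using $hM_k^-\Omega=-ij_k^-\Omega$ and \eqref{kubo}, we obtain
\[
\langle G_k^-\Omega,G_l^-\Omega\rangle=\omega(M_k^+hM_l^-)+i\sum_y\omega(j_k^+\tau_yX_l^-)=2SD_{kl}.
\]
Since $(a\cdot G_k)\Omega=\frac12(a_1+ia_2)G_k^-\Omega$, this is \eqref{GG} for $m=\mathsf e$. The general case follows by rotation.

Finally, let $e_k$ be the $k$-th lattice unit vector. The vector $(S^-_{e_k}-S^-_0)\Omega$ is annihilated by $\Pi_R$, so it equals $h^{1/2}\varphi_k$ for some $\varphi_k$. In $\langle\varphi_k,G_l^-\Omega\rangle$ the terms containing $X_l$ cancel by translation invariance, leaving $2iS\delta_{kl}$. Thus the vectors $G_l^-\Omega$ are linearly independent, and $D>0$.
\end{proof}

Equation \eqref{cell} says that $J_k\Omega$ has no component at momentum zero. We now turn this into an operator identity.

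\begin{lemma}\label{lem:dec}
Let $n:\T^d\to\Sp$ and $a_k:\T^d\to\mathbb R^3$ be smooth. Then
\begin{equation}\label{dec}
a_k(u)\cdot J_k=\sum_{r\ge R}\sum_{y\in Q_r}\Big(h_y^{1/2}V_{y,r}(u)+V_{y,r}(u)^*h_y^{1/2}\Big)+\sum_{z\in\Z^d}(\tau_z-1)Y_z(u),
\end{equation}
with smooth functions $V_{y,r}:\T^d\to\cA_{Q_r}$ and $Y_z=Y_z^*:\T^d\to\cQ$ such that $V_{y,r}P_n^r=0$. Together with all their $u$-derivatives, they obey $\|V_{y,r}\|=O(r^{-\infty})$ and $\|Y_z\|_p=O(|z|^{-\infty})$.
\end{lemma}

\begin{proof}
Cover $\Sp$ by two open sets, on each of which a rotation taking $\mathsf e$ to $m$ can be chosen smoothly in $m$. Split $a_k$ by a subordinate partition of unity, composed with $n$. Since $J_k$ is a vector operator and $h$ is invariant, it suffices to treat $n=\mathsf e$ and a single Cartesian component $J$ of one $J_k$.

\emph{Step 1: the gradient.} Call a site $z$ excited if $\tau_zP_{\mathsf e}=0$. The GNS space is the orthogonal sum of subspaces labelled by the finite set of excited sites. For a rectangular box $Q$, let $E_Q$ project onto those subspaces for which $Q$ is the smallest box containing this set. Then $\sum_QE_Q=1-|\Omega\rangle\langle\Omega|$.

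By \eqref{rankone} there is a unique $J_Q\in\cA_Q$ with $J_Q=J_QP^Q$ and $J_Q\Omega=E_QJ\Omega$. It satisfies $J_Q^*\Omega=0$, and $\|J_Q\|\le\|J-\mathbb E_rJ\|$ whenever $Q\not\subset Q_r$. Since $\omega(J)=0$, we have $J\Omega=\sum_QJ_Q\Omega$.

Let $\mathcal B$ be the set of boxes whose lowest corner is the origin. For $Q\in\mathcal B$, put $B=\sum_z\tau_{-z}J_{Q+z}\in\cA_Q$. Then $B=BP^Q$ and $B\Omega=\sum_zE_Q\,\tau_{-z}(J)\Omega$. Hence \eqref{cell} gives $\|B\Omega\|^2=0$, and so $B=0$. Define
\[
Y_z=\sum_{Q\in\mathcal B}\tau_{-z}\big(J_{Q+z}+J_{Q+z}^*\big).
\]
Then $\|Y_z\|_p=O(|z|^{-\infty})$, $\sum_zY_z=0$ and $\sum_z\tau_z(Y_z)\Omega=J\Omega$. Therefore
\[
W:=J-\sum_z(\tau_z-1)Y_z\qquad\text{satisfies}\qquad W\Omega=0 .
\]

\emph{Step 2: the remainder.} Call a local operator $B$ \emph{null} if $\omega_m(B)=0$ for all $m$. For $B\in\cA_{Q_r}$ this is equivalent to $\Pi_rB\Pi_r=0$, because an operator on an irreducible representation is determined by its coherent-state expectations. For any local $B$, the operators $h^{1/2}B+Bh^{1/2}$ and $(\tau_z-1)B$ are null. We insert the local pieces of $G_k$ and $Y_z$ into the definition of $W$. This gives self-adjoint null operators $W^{(r)}\in\cA_{Q_r}$, $r\geq R$, with $\|W-W^{(r)}\|=O(r^{-\infty})$.

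By \eqref{rankone}, $\|W^{(r)}P^r\|\le\|W-W^{(r)}\|$. Also $P^r\le\Pi_r$. Hence
\[
\hat W^{(r)}=W^{(r)}-W^{(r)}P^r-P^rW^{(r)}
\]
has the same properties as $W^{(r)}$, and in addition $\hat W^{(r)}P^r=0$. Set $W_r=\hat W^{(r)}-\hat W^{(r-1)}$, with $\hat W^{(R-1)}=0$. Then
\[
W=\sum_{r\ge R}W_r,\qquad\|W_r\|=O(r^{-\infty}),\qquad\Pi_rW_r\Pi_r=0,\qquad W_rP^r=0 .
\]
Let $K_r^{-1}$ be the inverse of $K_r$ on $\operatorname{ran}(1-\Pi_r)$, extended by zero. By Lemma \ref{lem:gap}, its norm is $O(r^2)$. Define
\[
V_{y,r}=\tfrac12h_y^{1/2}K_r^{-1}W_r(1+\Pi_r)\qquad\text{for }y\in Q_{r-R},
\]
and $V_{y,r}=0$ otherwise. Then $V_{y,r}P^r=0$, and $\sum_yh_y^{1/2}V_{y,r}=\frac12(1-\Pi_r)W_r(1+\Pi_r)$. Adding the adjoint gives $W_r-\Pi_rW_r\Pi_r=W_r$.
\end{proof}

\subsection{Dressed textures}

For a smooth map $m:\T^d\to\Sp$ we define the self-adjoint operators
\begin{equation}\label{Gamma}
g_m(u)=(\partial_km\times m)(u)\cdot G_k,\qquad\Gamma_m(u)=Nh^{1/2}-g_m(u).
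\end{equation}
By \eqref{GG} and \eqref{GJ},
\begin{equation}\label{square}
\omega_m(g_m^2)=\epsilon_m,\qquad\Gamma_m^2=N^2h-N(\partial_km\times m)\cdot J_k+g_m^2.
\end{equation}
The next lemma shows that $\Gamma_m$ almost annihilates an optimally dressed texture. Thus $\av{\Gamma_m^2}$ can serve as a relative energy.

\begin{lemma}\label{lem:dress}
For every smooth $m$ there are periodic states $\rho^m$ such that, uniformly in $x$ and for $B$ in bounded subsets of $\cQ$,
\begin{equation}\label{dress}
\rho^m(\tau_xB)=\omega_{m(x/N)}(B)+O(N^{-1}),\qquad\rho^m\big(\tau_x\Gamma_m(x/N)^2\big)=O(N^{-2}).
\end{equation}
If $\fh=\fh_0$, then $\rho^m$ is the product of the states $|m(x/N)\rangle$.
\end{lemma}

\begin{proof}
Write $A_k=\partial_km\times m$. Let $\sigma$ be the time-one automorphism generated by the derivation
\[
B\mapsto\frac iN\sum_x\big[B,A_k(x/N)\cdot\tau_xX_k\big].
\]
Let $\rho^m$ be the product of the states $|m(x/N)\rangle$, composed with $\sigma$.

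Fix $x$ and put $u=x/N$. Up to a phase, $|m(u+y/N)\rangle=e^{i\theta_y\cdot\bS}|m(u)\rangle$, where the shortest such rotation satisfies $\theta_y=y_kA_k(u)/N+O(|y|^2/N^2)$. Hence $\rho^m\circ\tau_x=\omega_{m(u)}\circ\tilde\sigma$. Here $\tilde\sigma$ is the automorphism $\tau_{-x}\sigma\tau_x$, followed by conjugation with these one-site rotations. Taylor's theorem for $\sigma$, and for the rotations acting on each local piece, gives
\[
\Big\|\tilde\sigma(B)-B-\frac iN\big[B,A_k(u)\cdot Z_k\big]\Big\|=O(N^{-2}).
\]
This implies the first claim. Applying it to $B=h^{1/2}$ and $B=g_m(u)$, we find $\tilde\sigma(\Gamma_m(u))=Nh^{1/2}+O(N^{-1})$ in norm. Since $\omega_{m(u)}(h)=0$, the second claim follows.
\end{proof}

\section{Proofs}

All constants below depend only on $h$, $w$, $T$ and finitely many derivatives of the functions involved. In particular, they are uniform in $t\in[0,T]$.

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:main}

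Since $Nh^{1/2}=\Gamma_m+g_m$, Lemma \ref{lem:dress} and \eqref{square} give $N^2\rho^m(h_x)=\epsilon_m(x/N)+O(N^{-1})$. Hence $\rho^{n_0}$ satisfies \eqref{init} with $\eta=O(N^{-1})$. This proves the last two assertions of the theorem.

For \eqref{main}, we shall control the two quantities
\[
\nu=\av{1-P_n},\qquad\cG=\av{\Gamma_n^2}.
\]
We need to estimate observables of the form
\begin{equation}\label{O}
\mathcal O=Na_k\cdot J_k+F,
\end{equation}
where $a_k:\T^d\to\mathbb R^3$ and $F=F^*:\T^d\to\cQ$ are smooth and independent of $N$. Their classical counterpart is the functional
\begin{equation}\label{Ocl}
\mathcal O^{\rm cl}(m)=\int_{\T^d}\Big(2\Re\,\omega_m\big((a_k\cdot G_k)\,g_m\big)+\omega_m(F)\Big)du .
\end{equation}
The following lemma is proved at the end of this section.

\begin{lemma}\label{lem:flat}
Suppose that $\mathcal O^{\rm cl}$ is flat at the smooth map $n$. For every $E_0$ there is a $C$ such that all periodic states with $N^2\av h\le E_0$ satisfy
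\[
|\av{\mathcal O}|\le C\big(\sqrt{\cG\nu}+\nu+N^{-\beta}\big).
\]
\end{lemma}

From now on, averages refer to $\rho_t$. By \eqref{dyn} and periodicity, every time-independent $B:\T^d\to\cQ$ satisfies
\begin{equation}\label{evol}
\frac d{dt}\av B=\sum_{y\in\Z^d}\big\langle i\big[N^2h+w,\tau_yB(\cdot+y/N)\big]\big\rangle .
\end{equation}
For $B=N^2h+w$, the terms with $y$ and $-y$ cancel by \eqref{shift}. So $\av{N^2h+w}$ is conserved, and \eqref{init} gives
\begin{equation}\label{apriori}
N^2\av h\le E_0\qquad\text{for all }t,
\end{equation}
with $E_0$ independent of $N$. For a constant $\lambda>0$ to be chosen, let $b=\kappa(n)+\lambda n$, and define the modulated energy
\[
\cK=\av{N^2h+w}-\cE(n)-S^{-1}\av{b\cdot\bS}+\int b\cdot n .
\]
By \eqref{init}, $\cK(0)\le C(\eta+N^{-1})$.

\medskip\noindent\emph{Coercivity.} We have
\[
\cK=\cG-\av{\mathcal O_1}+\lambda\av{1-S^{-1}n\cdot\bS},
\]
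where
\[
\mathcal O_1=\Gamma_n^2-N^2h-w+S^{-1}\kappa(n)\cdot\bS+\cE(n)-\int\kappa(n)\cdot n .
\]
By \eqref{square}, $\mathcal O_1$ is of the form \eqref{O}, with $a_k=-\partial_kn\times n$. It does not depend on $\lambda$, and
\[
\mathcal O_1^{\rm cl}(m)=\int\omega_m\big((g_m-g_n)^2\big)\,du-\Phi_1(m).
\]
This functional is flat at $n$ by Lemma \ref{lem:LL}, so Lemma \ref{lem:flat} applies to $\mathcal O_1$. Decomposing $\fh=\fh_0\oplus\fh_0^\perp$ and using Lemma \ref{lem:gap}, we also have
\[
1-S^{-1}n\cdot\bS\ge S^{-1}(1-P_n)-C(1-\Pi_{\{0\}})\ge S^{-1}(1-P_n)-Ch .
\]
In view of \eqref{apriori}, we can therefore fix $\lambda$, independently of $N$ and $t$, such that
\begin{equation}\label{coerc}
\cK\ge\tfrac12(\cG+\nu)-CN^{-\beta}.
\end{equation}

\medskip\noindent\emph{Time derivative.} The derivative of $\av{b\cdot\bS}$ contains the bare current $Nj_k$, to which Lemma \ref{lem:flat} does not apply. We integrate by parts in time, which amounts to adding a small boundary term. Put
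\[
B=b\cdot\bS+N^{-1}\partial_kb\cdot X_k,\qquad\tilde\cK=\cK-\frac1{NS}\av{\partial_kb\cdot X_k}=\cK+O(N^{-1}).
\]
By Taylor's theorem,
\[
\sum_y\tau_yB(u+y/N)=b(u)\cdot\bS_{\rm tot}+N^{-1}\partial_kb(u)\cdot Z_k+N^{-2}\sum_y\tau_yB_y(u),
\]
with self-adjoint $B_y$ satisfying $\|B_y(u)\|_p\le C_p(1+|y|)^2$. We insert this into \eqref{evol}.

The operator $h$ commutes with the first term. The commutator of $N^2h$ with the second term gives $N\partial_kb\cdot J_k$. Its commutator with the third term gives $h^{1/2}B'+B'h^{1/2}$, where $B'=\sum_yi[h^{1/2},\tau_yB_y]$ is bounded uniformly in $N$. By \eqref{apriori}, the average of this expression is at most $C\av h^{1/2}\le CN^{-1}$. The commutators of $w$ with the second and third terms are $O(N^{-1})$ in norm.

The energies $\av{N^2h+w}$ and $\cE(n)$ are conserved, and $b\cdot\dot n=0$. Taking the explicit time dependence of $b$ into account, we obtain
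\begin{equation}\label{deriv}
\frac d{dt}\tilde\cK=-S^{-1}\av{\mathcal O_2}+O(N^{-1}),
\end{equation}
where
\[
\mathcal O_2=N\partial_kb\cdot J_k+i[w,b\cdot\bS_{\rm tot}]+\dot b\cdot\bS-S\int\dot b\cdot n .
\]

Let us compute $\mathcal O_2^{\rm cl}$. By \eqref{GG},
\[
2\Re\,\omega_m\big((\partial_kb\cdot G_k)\,g_m\big)=S(\Re D_{kl})\,\partial_kb\cdot(\partial_lm\times m)+S(\Im D_{kl})\,\partial_kb\cdot\partial_lm .
\]
The last term integrates to zero because $\Im D$ is antisymmetric. The first term integrates to $-S\int b\cdot(D_{kl}\partial_k\partial_lm\times m)$. Since $\bS_{\rm tot}$ generates rotations,
\[
\omega_m\big(i[w,b\cdot\bS_{\rm tot}]\big)=-(b\times m)\cdot\nabla_m\mathsf w=b\cdot(\nabla_m\mathsf w\times m).
\]
Hence $\mathcal O_2^{\rm cl}=\Phi_2$, which is flat at $n$ by Lemma \ref{lem:LL}.

Lemma \ref{lem:flat}, \eqref{deriv} and \eqref{coerc} now yield
\[
\frac d{dt}\tilde\cK\le C\big(\cG+\nu+N^{-\beta}\big)\le C'\tilde\cK+C'' N^{-\beta}.
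\]
By Gr\"onwall's inequality and another use of \eqref{coerc},
\begin{equation}\label{final}
\cG(t)+\nu(t)\le C\big(\eta+N^{-\beta}\big)\qquad\text{for }0\le t\le T.
\end{equation}
This contains \eqref{main}.\hfill$\square$

\begin{proof}[Proof of Lemma \ref{lem:flat}]
We first show that $\av{\mathcal O}$ is close to some affine function of the magnetization. We then identify this function by testing with the states $\rho^m$.

Insert \eqref{dec} into \eqref{O}. By \eqref{shift}, the gradient terms give
\[
N\sum_z\av{(\tau_z-1)Y_z}=N\sum_z\av{Y_z(\cdot-z/N)-Y_z}=-\sum_z\av{z_k\partial_kY_z}+O(N^{-1}).
\]
In the other terms we write $Nh_y^{1/2}=\tau_y\Gamma_n(u+y/N)+\tau_yg_n(u+y/N)$. We have $V_{y,r}=V_{y,r}(1-P_n^r)$. Hence the Cauchy--Schwarz inequality, \eqref{shift} and \eqref{Pr} give
\[
\big|\av{\tau_y\big(\Gamma_n(\cdot+y/N)\big)V_{y,r}}\big|\le C\sup_u\|V_{y,r}(u)\|\,(1+r)^{d/2+1}\,\cG^{1/2}\big(\nu+N^{-2}\big)^{1/2}.
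\]
The energy bound implies $\cG\le C$. So the sum of these terms over $y$ and $r$ is at most $C(\sqrt{\cG\nu}+N^{-1})$. Replacing $g_n(u+y/N)$ by $g_n(u)$ in the remaining terms costs $O(N^{-1})$. We conclude that
\[
|\av{\mathcal O}-\av{F'}|\le C\big(\sqrt{\cG\nu}+N^{-1}\big),
\]
where
\[
F'=F-\sum_zz_k\partial_kY_z+\sum_{r,y}\Big(\tau_y(g_n)V_{y,r}+V_{y,r}^*\tau_y(g_n)\Big).
\]
This is a smooth self-adjoint function $\T^d\to\cQ$, independent of $N$, $E_0$ and the state. Lemma \ref{lem:dF} provides a number $c_0$ and a smooth field $\zeta\perp n$, determined by $F'$ and $n$, such that
\begin{equation}\label{affine}
\big|\av{\mathcal O}-c_0-S^{-1}\av{\zeta\cdot\bS}\big|\le C\big(\sqrt{\cG\nu}+\nu+N^{-\beta}\big).
\end{equation}

It remains to show that $c_0=0$ and $\zeta=0$. Let $m$ be smooth with $\|m-n\|_{C^1}\le1$. For large $N$, the states $\rho^m$ satisfy $N^2\av h\le E_0'$, with $E_0'$ depending only on $n$. So \eqref{affine} applies to them with a constant independent of $m$. Write
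\[
Na_k\cdot J_k=(\Gamma_m+g_m)(a_k\cdot G_k)+(a_k\cdot G_k)(\Gamma_m+g_m),\qquad\Gamma_n=\Gamma_m+g_m-g_n .
\]
By Lemma \ref{lem:dress}, as $N\to\infty$ we have in these states
\[
\av{\mathcal O}\to\mathcal O^{\rm cl}(m),\qquad\cG\to\int\omega_m\big((g_m-g_n)^2\big),\qquad\nu\to\int\omega_m(1-P_n).
\]
The last two limits are bounded by $C\|m-n\|_{C^1}^2$. Hence \eqref{affine} implies
\[
\Big|\mathcal O^{\rm cl}(m)-c_0-\int\zeta\cdot m\Big|\le C\|m-n\|_{C^1}^2 .
\]
The choice $m=n$ gives $c_0=0$. For $m=(n+\theta\zeta)/|n+\theta\zeta|$, flatness gives $\theta\int|\zeta|^2=O(\theta^2)$, and thus $\zeta=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:local}

Let $B\in\cA_{Q_r}$ and $\tilde B=B-\omega_m(B)$. Then $P_m^r\tilde BP_m^r=0$, so $\tilde B=(1-P_m^r)\tilde B+P_m^r\tilde B(1-P_m^r)$. The Cauchy--Schwarz inequality gives
\[
|\rho_t(\tau_xB)-\omega_m(B)|\le4\|B\|\,\rho_t\big(\tau_x(1-P_m^r)\big)^{1/2}.
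\]
We choose $m=n(t,x/N)$, square, and average over $x$. Then \eqref{Pr} and \eqref{final} prove \eqref{loc1}. The constant grows only polynomially in $r$. Summing over local pieces therefore extends \eqref{loc1} to operators $B=B(x/N)$ in a bounded subset of $\cQ$.

Next, $Nh^{1/2}=\Gamma_n+g_n$ implies
\[
\big|N^2\rho_t(h_x)-\rho_t(\tau_xg_n^2)\big|\le\rho_t(\tau_x\Gamma_n^2)+2\|g_n\|\,\rho_t(\tau_x\Gamma_n^2)^{1/2},
\]
with all functions evaluated at $x/N$. The average of the right side is at most $\cG+C\cG^{1/2}$. Now \eqref{loc2} follows from \eqref{final}, from \eqref{loc1} applied to $g_n^2$, and from $\omega_n(g_n^2)=\epsilon_n$.\hfill$\square$

\subsection{Proof of Remark \ref{rem:hub}}\label{sec:hub}

Write \eqref{hub} as a sum of bond operators $h_{xy}$, each containing the term $\frac{\mathsf U}{4d}\big((\hat n_x-1)^2+(\hat n_y-1)^2\big)$. The operator $h_{xy}$ vanishes on the spin triplet. On the singlet and one combination of the two doubly occupied states, it acts as
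\[
\begin{pmatrix}\mathsf J&-2\mathsf t\\-2\mathsf t&\mathsf J/4+\mathsf U/(2d)\end{pmatrix},
\]
which is positive definite by hypothesis. On the remaining states with an even number of electrons, it equals $\mathsf J/4+\mathsf U/(2d)$. With one or three electrons, its eigenvalues are $\mathsf J/4+\mathsf U/(4d)\pm\mathsf t$. These are positive because $(\mathsf J+\mathsf U/d)^2\ge\mathsf J(\mathsf J+2\mathsf U/d)>16\mathsf t^2$.

Thus $h_{xy}\ge0$ and $\ker h_{xy}=\operatorname{ran}\Pi_{\{x,y\}}$. Assumption \ref{ass} holds with $h=(2\cdot3^{d-1})^{-1}\sum h_{xy}$, where the sum is over the bonds in $Q_1$.

On a large torus put $|x,y\rangle=c_{x\downarrow}^*c_{y\uparrow}\Omega_L$, so that $|y,y\rangle=S_y^-\Omega_L$. For $y=x+e_k$,
\[
h_{xy}|y,y\rangle=\frac{\mathsf J}2\big(|y,y\rangle-|x,x\rangle\big)+\mathsf t\big(|y,x\rangle-|x,y\rangle\big)=-h_{xy}|x,x\rangle .
\]
Hence the first term in \eqref{D} equals $\frac{\mathsf J}2\delta_{kl}$, and
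\[
I_k\Omega_L=i\mathsf t\sum_x\big(|x+e_k,x\rangle-|x,x+e_k\rangle\big).
\]
These vectors are mutually orthogonal and have squared norm $2\mathsf t^2L^d$. The hopping term annihilates them, since the contributions of the doubly occupied site and of the hole cancel at momentum zero. The on-site term acts on them as $\mathsf U$. The exchange term contributes $\mathsf J/4$ for each of the $4d-1$ bonds touching one of these two sites. Thus $I_k\Omega_L$ is an eigenvector of $H_L$ with eigenvalue $\mathsf U+(d-\frac14)\mathsf J$, and \eqref{Dhub} follows.

For $w=0$, changing a scalar stiffness in \eqref{LL} rescales time. This gives the last assertion.\hfill$\square$

\begin{thebibliography}{99}\small
\bibitem{BDF} S. Bachmann, W. De Roeck and M. Fraas, \emph{The adiabatic theorem and linear response theory for extended quantum systems}, Commun. Math. Phys. 361 (2018), 997--1027.
\bibitem{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele and R. Sims, \emph{Automorphic equivalence within gapped phases of quantum lattice systems}, Commun. Math. Phys. 309 (2012), 835--871.
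\bibitem{Br} Y. Brenier, \emph{Convergence of the Vlasov--Poisson system to the incompressible Euler equations}, Comm. Partial Differential Equations 25 (2000), 737--754.
\bibitem{CKMR} M. Christandl, R. K\"onig, G. Mitchison and R. Renner, \emph{One-and-a-half quantum de Finetti theorems}, Commun. Math. Phys. 273 (2007), 473--498.
\bibitem{CGS} M. Correggi, A. Giuliani and R. Seiringer, \emph{Validity of the spin-wave approximation for the free energy of the Heisenberg ferromagnet}, Commun. Math. Phys. 339 (2015), 279--307.
\bibitem{DW} W. Ding and Y. Wang, \emph{Local Schr\"odinger flow into K\"ahler manifolds}, Sci. China Ser. A 44 (2001), 1446--1464.
\bibitem{FKL} J. Fr\"ohlich, A. Knowles and E. Lenzmann, \emph{Semi-classical dynamics in quantum spin systems}, Lett. Math. Phys. 82 (2007), 275--296.
\bibitem{GMI} O. Gamayun, Y. Miao and E. Ilievski, \emph{Domain-wall dynamics in the Landau--Lifshitz magnet and the classical-quantum correspondence for spin transport}, Phys. Rev. B 99 (2019), 140301.
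\bibitem{G} M. Griesemer, \emph{On the dynamics of polarons in the strong-coupling limit}, Rev. Math. Phys. 29 (2017), 1750030.
\bibitem{HW} M. B. Hastings and X.-G. Wen, \emph{Quasiadiabatic continuation of quantum states}, Phys. Rev. B 72 (2005), 045141.
\bibitem{LL} L. Landau and E. Lifshitz, \emph{On the theory of the dispersion of magnetic permeability in ferromagnetic bodies}, Phys. Z. Sowjetunion 8 (1935), 153--169.
\bibitem{LMRSS} N. Leopold, D. Mitrouskas, S. Rademacher, B. Schlein and R. Seiringer, \emph{Landau--Pekar equations and quantum fluctuations for the dynamics of a strongly coupled polaron}, Pure Appl. Anal. 3 (2021), 653--676.
\bibitem{LNR} M. Lewin, P. T. Nam and N. Rougerie, \emph{Remarks on the quantum de Finetti theorem for bosonic systems}, Appl. Math. Res. Express (2015), 48--63.
\bibitem{LR} E. H. Lieb and D. W. Robinson, \emph{The finite group velocity of quantum spin systems}, Commun. Math. Phys. 28 (1972), 251--257.
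\bibitem{MZ} S. Michalakis and J. P. Zwolak, \emph{Stability of frustration-free Hamiltonians}, Commun. Math. Phys. 322 (2013), 277--302.
\bibitem{MPP} G. Misguich, N. Pavloff and V. Pasquier, \emph{Domain wall problem in the quantum XXZ chain and semiclassical behavior close to the isotropic point}, SciPost Phys. 7 (2019), 025.
\bibitem{M} D. Mitrouskas, \emph{A note on the Fr\"ohlich dynamics in the strong coupling limit}, Lett. Math. Phys. 111 (2021), 45.
\bibitem{MPS} M. Moser, A. Prets and W. L. Spitzer, \emph{Time evolution of spin waves}, Phys. Rev. Lett. 83 (1999), 3542.
\bibitem{NSY1} B. Nachtergaele, R. Sims and A. Young, \emph{Lieb--Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems}, Contemp. Math. 717 (2018), 93--115.
\bibitem{NSY2} B. Nachtergaele, R. Sims and A. Young, \emph{Quasi-locality bounds for quantum lattice systems. I}, J. Math. Phys. 60 (2019), 061101.
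\bibitem{NY} B. Nachtergaele and H.-T. Yau, \emph{Derivation of the Euler equations from quantum dynamics}, Commun. Math. Phys. 243 (2003), 485--540.
\bibitem{Q} J. Quastel, \emph{Diffusion of color in the simple exclusion process}, Comm. Pure Appl. Math. 45 (1992), 623--679.
\bibitem{SV} R. Strack and D. Vollhardt, \emph{Rigorous criteria for ferromagnetism in itinerant electron systems}, Phys. Rev. Lett. 72 (1994), 3425.
\bibitem{SSB} P. L. Sulem, C. Sulem and C. Bardos, \emph{On the continuous limit for a system of classical spins}, Commun. Math. Phys. 107 (1986), 431--454.
\bibitem{T} H. Tasaki, \emph{Ferromagnetism in Hubbard models}, Phys. Rev. Lett. 75 (1995), 4678.
\bibitem{V} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, Pitman Res. Notes Math. Ser. 283 (1993), 75--128.
\bibitem{Y} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. 22 (1991), 63--80.
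\end{thebibliography}

\end{document}
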